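\documentclass[11pt, a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{mcor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\newtheorem{defi}[lem]{Definition}

\def\eps{\varepsilon}
\def\De{\Delta}
\def\Om{\Omega}
\def\La{\Lambda}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\bB{\mathbf B}
\def\hd{\mathrm{dim}_{\mathrm H}}
\def\dist{\mathrm{dist}}
\def\diam{\mathrm{diam}\,}
\def\Leb{\mathrm{Leb}}

\begin{document}
\title{Counting the steps of the devil's staircase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lyubich proved that almost every real quadratic map is regular or stochastic. We show that the exceptional parameters form a set of Hausdorff dimension $D$ with $\frac12<D<1$, and that there are $\eps^{-D+o(1)}$ hyperbolic intervals longer than $\eps$. The exponent is universal. This establishes the scaling law proposed by Farmer in 1985.

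The proofs rest on an exact exponent for the topological entropy: it has $\eps^{-1/2+o(1)}$ plateaus longer than $\eps$.
\end{abstract}

\section{Introduction}

This paper concerns the sizes of the periodic windows of the quadratic family $f_a(x)=x^2+a$, $a\in[-2,\frac14]$. A parameter is \emph{regular} if $f_a$ has a hyperbolic attracting cycle, and \emph{stochastic} if $f_a$ has an absolutely continuous invariant probability (\emph{acip}). The set $\cH$ of regular parameters is open and dense \cite{GraSwi,LyuII}; we call its components \emph{hyperbolic intervals}. Stochastic parameters have positive measure \cite{Jak}. Lyubich \cite{LyuAnn} proved that the remaining set $\cE$ has measure zero.

The topological entropy $h(a)$ is continuous and monotone \cite{MilThu}, and its graph is a devil's staircase. A \emph{plateau} is a maximal non-trivial interval on which $h$ is constant. Dobbs and Mihalache \cite{DobMih} found how steeply the staircase rises at a typical non-flat parameter; see also Tiozzo \cite{Tio}. Our first result says how long its steps are. Throughout the introduction, $J$ is any open parameter interval on which the entropy is not constant.

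\begin{thm}\label{thmPlateau}
As $\eps\to0$, the number of plateaus which meet $J$ and are longer than $\eps$ is $\eps^{-1/2+o(1)}$.
\end{thm}

Each plateau of positive entropy contains a copy of the whole family. Taking all these copies into account changes the exponent.

\begin{thm}\label{thmCount}
There is a constant $D\in(\frac12,1)$, independent of $J$, such that the number of hyperbolic intervals which meet $J$ and are longer than $\eps$ is $\eps^{-D+o(1)}$.
\end{thm}

The same constant gives the sharp form of Lyubich's dichotomy.

\begin{thm}\label{thmDim}
The parameters which are neither regular nor stochastic satisfy
$$\hd(\cE\cap J)=\hd(\cE)=D<1.$$
Those among them which are not infinitely renormalisable form a set of dimension at most $\frac12$.
\end{thm}

\subsection{Fat fractals}

The non-regular parameters form a nowhere dense set of positive measure. For such a set $S$, write $S_\eps$ for its $\eps$-neighbourhood. Then $\Leb(S_\eps\setminus S)$ measures the parameters which may be wrongly assigned to $S$ at resolution $\eps$.

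On numerical grounds, Farmer \cite{Far} proposed that for the chaotic parameters this error scales as a power $\eps^\beta$, with $\beta\approx0.45$, and that $\beta$ is universal. A related exponent was studied by Grebogi, McDonald, Ott and Yorke \cite{GMOY}. Hunt and Ott \cite{HunOtt} argued heuristically that the exponent becomes $\frac12$ if only outermost windows are removed. Both laws hold, up to a factor $\eps^{o(1)}$.

\begin{mcor}\label{corFat}
Let $S$ be the set of non-regular parameters and $S'$ the set of parameters at which $h$ is not locally constant. Then
$$\Leb(S_\eps\setminus S)=\eps^{1-D+o(1)},\qquad \Leb(S'_\eps\setminus S')=\eps^{1/2+o(1)}.$$
In particular Farmer's exponent exists, equals $1-\hd(\cE)$, and lies in $(0,\frac12)$.
\end{mcor}

\subsection{Unimodal families}

\begin{defi}
A \emph{transversal family} is a holomorphic family $(f_t)$ of quadratic-like maps with critical point $0$, defined near a compact real interval $T$ and real for real $t$. We require that it be transverse to the hybrid classes along $T$, and that straightening map $T$ homeomorphically onto $[-2,0]$.
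\end{defi}

\begin{thm}\label{thmUniv}
Theorems~\ref{thmPlateau} and~\ref{thmCount} hold for every transversal family, with the same constant $D$. The infinitely renormalisable parameters in $J$ form a set of Hausdorff dimension $D$.
\end{thm}

\subsection{Further remarks}

Lyubich \cite{LyuBig} showed that the infinitely renormalisable parameters have dimension at least $\frac12$. The lower bound in Theorem~\ref{thmPlateau} uses the same mechanism. Avila and Moreira announced, in the unpublished manuscript \cite{AviMor}, that this dimension is less than one. We do not use their result, which is recovered here.

Our main contribution is the upper bound in Theorem~\ref{thmPlateau}, with the exact exponent and with no parameters excluded. It is what allows windows at all depths of renormalisation to be summed, and the total to be independent of the family. We rely on Lyubich's parapuzzle \cite{LyuIII} and on his renormalisation theory \cite{LyuFCT,LyuAnn}. We do not compute $D$, nor remove the terms $o(1)$.

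\subsection{Structure}

Section~\ref{sectPrel} states the results we quote. Suppose the critical value reaches $0$ with derivative $\La$, and moves with speed $\tau$ relative to the nearby preimage of $0$. The corresponding window then has length about $1/(\tau\La^2)$, and the exponent $\frac12$ comes from this square. The difficulty is that $\tau$ is not bounded away from $0$ or $\infty$ a priori, and puzzle pieces may have very bad shapes.

In \S\ref{sectSpeed} we define $\tau$ as a ratio of distances to the boundary, in phase and in parameter space, so that the shapes cancel. We show that $\tau$ changes by a bounded factor from one level of the principal nest to the next, except in central cascades, which are treated separately. In \S\ref{sectSum} we sum over the nest. Lower bounds are proven in \S\ref{sectLower}, and the theorems are deduced in \S\ref{sectAll}.

\section{Preliminaries}\label{sectPrel}

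\subsection{Notations and conventions}

We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Constants may depend on the family and on exponents such as $s,\delta$. They never depend on the puzzle piece or its level.

For a simply connected domain $\Om$, put $r(\Om,x)=\dist(x,\partial\Om)$. A set $X$ is \emph{bounded in} $\Om$ if its hyperbolic diameter is at most a constant. In that case $\diam X\lesssim r(\Om,x)\asymp r(\Om,y)$ for $x,y\in X$. Moreover, by Koebe's theorem, conformal maps of $\Om$ distort ratios of distances in $X$ by a bounded factor.

We use the $\lambda$-lemma in the following form \cite{Slo}. A holomorphic motion over $\Om$ extends to a motion of $\C$, which can be taken real-symmetric if the data are. Between parameters of a set bounded in $\Om$, the extension is uniformly quasiconformal, hence quasisymmetric.

\begin{lem}\label{lemZero}
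Let $\phi$ be holomorphic on the unit disc and omit the value $1$. Suppose that $|\phi(0)|\le A$ and that $\phi$ has at most one zero $t_*$, counted with multiplicity; put $t_*=\infty$ if there is none. Then $\phi$ is bounded on compact sets in terms of $A$. If also $|\phi(t_1)|\ge1/A$ for some $|t_1|\le1-1/A$, then
$$|\phi(0)|\asymp\min(1,|t_*|),$$
with constants depending only on $A$.
\end{lem}
\begin{proof}
The function $\sqrt{1-\phi}$ omits $0$ and one of $\pm1$, so Schottky's theorem gives the bound. It follows that $|\phi(0)|\lesssim\min(1,|t_*|)$. Now take a convergent sequence of such functions with $\phi(0)\to0$. The limit is not identically zero. By Hurwitz's theorem it has a simple zero at $0$, so $|t_*|\asymp|\phi(0)|$ along the sequence.
\end{proof}

\subsection{Renormalisation}

Let $\cA$ be the set of types of first renormalisation of a real quadratic map. One type has period two; the others are \emph{primitive}. In a transversal family $F$, a word $w\in\cA^n$ determines a closed \emph{window} $W_w$. Windows with $n=1$ are \emph{maximal}. Hyperbolic intervals correspond to words: that of $w$ is the part of $W_w$ on which the $n$th renormalisation has an attracting fixed point. The plateaus of positive entropy are the windows $W_{2\cdots2a}$ with $a$ primitive.

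Let $T_w\subset W_w$ be the interval on which the $n$th renormalisation straightens to a parameter in $[-2,0]$. The normalised renormalisations over $T_w$ form a transversal family $F_w$. We always rescale the parameter interval of a family to unit length, and put $|w|_F=|T_w|$. Thus
\begin{equation}\label{equMult}
|uv|_F=|u|_F\,|v|_{F_u}.
\end{equation}
The \emph{holonomy} between two families matches hybrid equivalent maps. It preserves windows. By a \emph{full family} we mean a real-symmetric proper unfolded quadratic-like family, equipped with a holomorphic motion of its fundamental annulus, as in \cite{LyuIII}.

\begin{fact}[\cite{DouHub,LyuFCT}]\label{factHol}
Every real quadratic-like map with connected Julia set belongs to a full family transverse to the hybrid classes, obtained by fixing its external class.

Given a compact set of families transverse to the hybrid classes and $\eta>0$, there are $\kappa,C>0$ with the following property. On any interval where corresponding maps of two of the families are $\kappa$-close, the holonomy and its inverse are $(1-\eta)$-H\"older with constant $C$.
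\end{fact}

The second statement is the $\lambda$-lemma for the hybrid lamination. The next fact is part of the hyperbolicity of the full renormalisation horseshoe.

\begin{fact}[\cite{LyuAnn}]\label{factRen}
For a transversal family $F$, all the families $F_w$ lie in a compact set of transversal families. For $G,G'$ in such a set, the distance between corresponding maps of $G_w$ and $G'_w$ tends to zero, uniformly, as the length of $w$ tends to infinity.
\end{fact}

\subsection{The principal nest}\label{sectNest}

Fix a full family. We recall the construction of \cite{LyuII,LyuIII}, often suppressing the parameter $t$.

Let $\alpha$ be the dividing fixed point and $\alpha'$ its other preimage. Let $V^*$ be the Yoccoz piece whose real trace joins $\alpha$ to $\alpha'$, and let $Z$ be the piece on the other side of $\alpha'$. The Misiurewicz wake $O=\{t:f^2(0)\in Z\}$ contains all primitive maximal windows. Its root $t_*$ is an endpoint of the period-two window. The component of $f^{-2}(Z)$ containing $0$ is compactly contained in $V^*$. It is the domain $V$ of level one.

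A \emph{piece} $\De$ of level $l\ge1$ is a Jordan disc of parameters for which $0$ first returns to the domain $V$ of level $l$ with a given itinerary. We only consider pieces which meet the real line. The first return map is
$$g:\textstyle\bigcup_i V_i\to V .$$
It has degree two on $V_0\ni0$, where we write it $g_0=f^n$, and it is conformal on the other $V_i$. Put
$$P=\De\cap\R,\qquad I=V\cap\R,\qquad v=f^n(0),\qquad \La=|(f^{n-1})'(f(0))|.$$
The \emph{centre} $t_c\in P$ is the parameter with $v=0$.

Let $V^0=V$, $V^{j+1}=g_0^{-1}(V^j)$ and $\De^j=\{t\in\De:v\in V^j\}$. The real trace $W$ of $\cM=\bigcap_j\De^j$ is a primitive maximal window, and every such window arises in this way. We denote by $\cK$ the filled Julia set of $g_0$.

For $t\in\De^N\setminus\De^{N+1}$ we say there is a \emph{cascade} of length $N\ge0$. The domain of the next level is then $V'=V^{N+1}$. The \emph{letters} are the components of $g_0^{-k}(V_i)$ with $i\ne0$ and $0\le k\le N$; each is mapped conformally onto $V$. If $0$ returns to $V'$, then the point
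$$Y=g_0^N(v)$$
lies in some $V_i$ with $i\neq0$, and follows a finite word of letters until it lands in $V'$. This itinerary defines a piece $\De'$ of level $l+1$, a \emph{child} of $\De$. Primes refer to a child and minus signs to the parent. Let $1/q$ be the modulus of the derivative of the word at $Y$, and let $E=|(g_0^N)'(v)|$. Then
\begin{equation}\label{equChain}
\La'=\La E/q .
\end{equation}

To a child we attach a disc $\Om\supset\De'$ and a point $\xi(t)=f_t^m(0)\in V$, defined for $t\in\Om$. If $N=0$, then $\Om=\De$ and $\xi=v$. If $N\ge1$, then $\Om$ is the component of $\{t:Y\in V_i\}$ containing $\De'$, and $\xi=g(Y)$. We regard $O$ as the parent of the pieces of level one, with $V^-=V^*$, $\Om^-=O$ and $\xi^-=f^2(0)\in Z$.

\begin{fact}[{\cite[Theorem~III]{LyuII}, \cite[Theorem~A and \S3]{LyuIII}}]\label{factNest}
\mbox{}
\begin{enumerate}
\item[(a)] For $t\in P$, the modulus of $V\setminus V_0$ is $\gtrsim l$.
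\item[(b)] The set $\De^1$ and each child of $\De$ are bounded in $\De$.
\item[(c)] The boundaries of $V$ and of the $V_i$ move holomorphically over $\De$. Those of $V'$ and of the domains of first landing to $V'$ move holomorphically over $\Om$.
\item[(d)] The point $\xi$ has winding number one. Thus, let $h_t$ be a holomorphic motion of $\partial V\cup X$ over $\Om$, continuous up to $\partial\Om$, where $X\subset V$. Then $t\mapsto h_t^{-1}(\xi(t))$ is a homeomorphism from $\{t:\xi(t)\in h_t(X)\}$ onto $X$. It is $K$-quasiconformal in the interior if the $h_t$ are.
\item[(e)] Let $h_t$ be a $K$-quasiconformal holomorphic motion of $V\setminus V_0$ over $\De$, based at $t_c$ and equivariant on the boundary. Its lifts define a $K$-quasiconformal homeomorphism $\Theta:\De\setminus\cM\to(V\setminus\cK)(t_c)$ such that $Y(t)=h_t\big(g_{0,t_c}^N(\Theta(t))\big)$ on $\De^N\setminus\De^{N+1}$.
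\end{enumerate}
\end{fact}

\section{The speed of the critical value}\label{sectSpeed}

In this section and the next, the family is full unless stated otherwise.

\subsection{Cells}

\begin{lem}\label{lemGeom}
Let $t\in P$.
\begin{enumerate}
\item[(i)] The map $f^{n-1}:f(V_0)\to V$ extends conformally onto $V^-$ and has bounded distortion. Moreover $\La\gtrsim1/|I|\gtrsim e^{cl^2}$ for some $c>0$.
\item[(ii)] Every $V_i$ is bounded in $V$, except possibly, when $N^-\ge1$, the two components of $(g_0^-)^{-1}(V)$.
\end{enumerate}
\end{lem}
\begin{proof}
By Fact~\ref{factNest}(a), $V$ is bounded in $V^-$. A first landing map from a subset of $f(V)$ onto $V$ consists of $f^{n^--1}$ followed by letters of the parent. It therefore extends conformally onto $V^-$. The domain of the extension lies in $f(V)$, unless there are no letters and $N^-\ge1$. At level one, the landing maps likewise extend onto $V^*$ with domain in $f(V)$. Pulling back by the double cover $f:V\to f(V)$ preserves boundedness, which gives (ii).

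Since $f(V_0)$ is bounded in $f(V)$, its real trace has length $\lesssim r(f(V),f(0))\lesssim|I|^2$. This trace is mapped onto $I$, so $\La\gtrsim1/|I|$. Summing the moduli in Fact~\ref{factNest}(a) gives $|I|\lesssim e^{-cl^2}$.
\end{proof}

We call the two exceptional letters in (ii) \emph{immediate}. They are conformal pullbacks of $V$ by $g_0^-$. Hence they, and the domains of all words in them, move holomorphically over $\Om^-$.

A \emph{cell} is a set $U=\psi(V_i)$, where $V_i$ is not immediate ($i=0$ is allowed) and $\psi$ is the inverse of a possibly empty word in immediate letters. By the Schwarz lemma, cells are bounded in $V$. Every domain of landing to $V'$ inside $V$ lies in a cell.

For the wake $O$ we define cells differently. Fix a holomorphically moving disc $X\Subset V^*$ which contains the domain of level one well inside. A cell is a set $\psi(X)$, where $\psi:V^*\to Z$ is the inverse branch along a real landing itinerary.

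\begin{lem}\label{lemSpeed}
Let $t_0\in\Om$ be real, with connected Julia set, and let $\xi(t_0)$ lie in a cell $U$. Let $z$ be holomorphic on $\Om$, with $z(t)\in\overline{U(t)}$. Then $\xi(t)=z(t)$ has exactly one solution $t_z$. The pair $\{t_0,t_z\}$ is bounded in $\Om$, and
\begin{equation}\label{equSpeed}
\frac{|t_z-t_0|}{r(\Om,t_0)}\asymp\frac{|\xi(t_0)-z(t_0)|}{r(V,\xi(t_0))}.
\end{equation}
The same holds for $\Om=O$, with $Z$ in place of $V$; there $r(O,t_0)\asymp r(Z,\xi(t_0))$.
\end{lem}
\begin{proof}
It suffices to prove the following.
\begin{itemize}
\item[$(*)$] The function $\xi-z$ has a single, simple zero, at bounded hyperbolic distance from $t_0$. At some $t_1$, also at bounded distance from $t_0$, the hyperbolic distance in $V$ from $\xi(t_1)$ to $U(t_1)$ is bounded below.
\end{itemize}
Indeed, let $z'(t)$ be the continuation of a point of $\partial V$ nearest to $\xi(t_0)$, and put $\phi=(\xi-z)/(z'-z)$. This function omits $1$. As $U$ is bounded in $V$, $|\phi(t_0)|$ is bounded and comparable to the right side of \eqref{equSpeed}. By the $\lambda$-lemma, $|\phi(t_1)|\gtrsim1$. Lemma~\ref{lemZero}, transported by the Riemann map of $\Om$, gives \eqref{equSpeed}.

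\smallskip
\emph{The wake.} The piece $Z$ moves holomorphically over a neighbourhood of $\overline O$. The function $\xi-\alpha'$ has a simple zero at $t_*$, and the rays bounding $Z$ land non-tangentially to $\R$. Hence $O$ contains a sector at $t_*$, and $r(O,t_0)\asymp|t_0-t_*|\asymp r(Z,\xi(t_0))$.

If $t_0$ stays away from $t_*$, the cells concerned stay in a compact part of $Z$. Then $(*)$ follows from properness and the winding number.

Let $t_0$ be near $t_*$. The itinerary begins with some number $j$ of steps near $\alpha$. Let $\mu$ be the multiplier of $\alpha$ at $t_*$, and linearise. For any fixed $R$, and $t\in O$ with $|t-t_*|\le R|t_0-t_*|$, the cell $U(t)$ lies at distance $\asymp|\mu|^{-j}\asymp|t_0-t_*|$ from both $\alpha'$ and $\partial Z$. The constants are independent of $R$ once $t_0$ is close enough to $t_*$. This locates the zero. For $t_1$, take a real parameter with $|t_1-t_*|$ a large fixed multiple of $|t_0-t_*|$.

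\smallskip
In the remaining cases we shall find an annulus $A$ which surrounds $U$, is bounded in $V$, has definite modulus, and lies at hyperbolic distance at least $1$ from $U$. We shall also find a motion of $\partial V\cup\partial U\cup A$ over $\Om$ which is uniformly quasiconformal on $A$.

This implies $(*)$. By Fact~\ref{factNest}(d), $\{t:\xi(t)\in A(t)\}$ is an annulus of definite modulus. It surrounds $t_0$ and all zeros of $\xi-z$, and $\xi-z$ winds once along its core curve. That curve is bounded in $\Om$. By the $\lambda$-lemma any of its points serves as $t_1$.

\smallskip
\emph{The case $N\ge1$.} Extend the motion of $\partial V\cup\partial U$ over $\De$ to $\C$. By Fact~\ref{factNest}(b) it is uniformly quasiconformal on $\Om\subset\De^1$. For $A$ take a hyperbolic annulus centred at $\xi(t_0)$, with suitable bounded radii.

\smallskip
\emph{The case $\Om=\De$.} First note that $\De$ is bounded in $\Om^-$. If $N^-=0$ this is Fact~\ref{factNest}(b); otherwise it follows from the cases already proven. Let $H_t$ be a motion of $\C$ over $\Om^-$ which moves $V^-$, $V$, $f(V)$, the domains of landing to $V$ and the domains of words in immediate letters. It is uniformly quasiconformal on $\De$. For $t\in\De$ the critical value stays in the landing domain $f(V_0)$. So $H_t$ lifts by $f$ to a motion
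\begin{equation}\label{equLift}
h_t\ \text{ of }\ V\setminus V_0\ \text{ over }\De,
\end{equation}
with the same dilatation, which moves the $V_i$.

Write $U=\psi(V_i)$. Use $H_t$ outside $\psi(V)$, and $\psi_t\circ h_t\circ\psi^{-1}$ on $\psi(V\setminus V_0)$. We obtain a uniformly quasiconformal motion of $V\setminus\psi(V_0)$ which moves $\partial U$. The single hole $\psi(V_0)$ is bounded in $V$. Hence some hyperbolic annulus centred at $\xi(t_0)$, with bounded radii, has the required properties and misses the hole.
\end{proof}

With $\xi=f^m(0)$, define the \emph{speed}
$$\tau(\Om,t)=\frac{r(V,\xi(t))}{r(\Om,t)\,|(f^{m-1})'(f(0))|},$$
again with $Z$ in place of $V$ for the wake. For a piece $\De$, with $\xi=v$, we write $\tau=\tau(\De,t)$.

\begin{cor}\label{corSpeed}
For $t\in P$ we have $\tau\asymp\tau(\Om^-,t)$. In particular $\tau\asymp1$ at level one. If $x$ is holomorphic on $\Om^-$ with values in $\overline V$, the solution of $v=x$ lies at distance $\asymp|v(t)-x(t)|/(\tau\La)$ from $t$. Consequently
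\begin{equation}\label{equSizes}
|P|\asymp\frac{|I|}{\tau\La},\qquad |t-t_c|\asymp\frac{|v|}{\tau\La}.
\end{equation}
\end{cor}
\begin{proof}
Let $L$ be the domain of landing to $V$ which contains $\xi^-(t)$. It lies in a cell, and is mapped onto $V$ with bounded distortion. The boundary of $\De$ consists of the parameters $t_z$ with $z\in\partial L$. By \eqref{equSpeed},
$$\frac{r(\De,t)}{r(\Om^-,t)}\asymp\frac{r(L,\xi^-)}{r(V^-,\xi^-)},$$
with $Z$ in the last denominator at level one. This is the first claim. For the second, apply \eqref{equSpeed} to the pullback of $x$ to $L$. Taking for $x$ the endpoints of $I$, or $0$, gives \eqref{equSizes}.
\end{proof}

\subsection{Cascades}\label{sectCascade}

Let $N\ge1$ and $A_N=(\De^N\setminus\De^{N+1})\cap\R$. Base the motion \eqref{equLift} at $t_c$ and extend it to $\C$, fixing $0$. The extension is uniformly quasisymmetric for $t\in\De^1$. Let $\Theta$ be given by Fact~\ref{factNest}(e), and put $Y_c(t)=h_t^{-1}(Y(t))$.

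Fix $t_0\in A_N$ and work, for the moment, in the dynamical plane of $t_c$. The set $V^2$ contains $\cK\ni0$ and is bounded in $V_0$, while $Y_c\notin V_0$. So for a small constant $c$ the disc $B$ of radius $c|Y_c|$ about $Y_c=Y_c(t_0)$ misses $\cK$. Using the extension in Lemma~\ref{lemGeom}(i), the branch of $g_0^{-N}$ sending $Y_c$ to $\Theta(t_0)$ is univalent on $B$.

Let $\bB\ni t_0$ be the image of $B$ under the uniformly quasiconformal map $\Theta^{-1}\circ g_0^{-N}$, and put
$$\varrho=\varrho(t_0)=r(\bB,t_0)\le\dist(t_0,W).$$
The function $Y$ is holomorphic and non-zero on $\bB$. For $t\in\bB$, it lies in $V\setminus V_0$ exactly when the corresponding point of $B$ does.

\begin{lem}\label{lemBall}
If $Y(t_0)\in V_i$ then, at $t_0$,
$$\varrho\,\frac{r(V_i,Y)}{|Y|}\lesssim r(\Om,t_0)\lesssim\dist(t_0,W)\,\frac{r(V_i,Y)}{|Y|}.$$
\end{lem}
\begin{proof}
Let $z\in\partial V_i$ with $|Y-z|\le|Y|/2$. On $\bB$ the function $\phi=1-Y/z$ omits $1$. Since $\Theta$ is a homeomorphism, it has at most one zero, which is simple. The connected set $V\setminus V_0$ contains a point of the half-size disc $\frac12B$ at distance $\gtrsim|Y_c|$ from $z(t_c)$. At the corresponding parameter, $|\phi|\gtrsim1$ by quasisymmetry of $h_t$. Lemma~\ref{lemZero} gives
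$$\min(\varrho,|t_z-t_0|)\asymp\varrho\,|Y-z|/|Y|,$$
where $t_z$ is the zero, or $\infty$. If $|Y-z|>|Y|/2$, then $|t_z-t_0|\gtrsim\varrho$ by quasisymmetry. This proves the lower bound, and the upper bound when $r(V_i,Y)/|Y|$ is small. Otherwise use that $\Om$ misses $W$.
\end{proof}

Put $\rho=\dist(t_0,W)/|t_0-t_c|\le1$.

\begin{lem}\label{lemCascade}
We have $E\gtrsim1$ and $\rho E^{-1/2}\lesssim N^{-2}$.
\end{lem}
\begin{proof}
Work at $t_0$. By Fact~\ref{factNest}(a) and Lemma~\ref{lemGeom}(i), a real, uniformly quasiconformal map of $\C$ conjugates $g_0$ on $V_0$ to $x^2+b$, with $b\in\R\setminus[-2,\frac14]$. Let $x_0=b,\dots,x_N$ correspond to $v,\dots,Y$.

As above, $\dist(Y,\cK)\gtrsim|Y|$. The sequence $|x_j|$ increases, and $x_N$ is far from the fixed points relative to $|x_N|$. Hence $|x_N-x_j|\gtrsim|x_N|$ for $j<N$. The branch of $g_0^{-N}$ sending $Y$ to $v$ is therefore univalent on a disc of radius $\gtrsim|Y|$, and its image misses $\cK$. By Koebe's theorem,
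$$E\gtrsim|Y|/\dist(v,\cK).$$
By quasisymmetry, this ratio dominates a fixed positive power of the same ratio for the polynomial.

If $b<-2$, the distance to the Julia set is multiplied by at least $4$ at each step. Then $E$ grows exponentially with $N$ and we are done. If $b>\frac14$, let $N_1$ be the number of $j<N$ with $x_j\le2$. Later points at least double at each step, so $E\gtrsim e^{c(N-N_1)}$. It remains to show that $\rho\lesssim N_1^{-2}$ when $\frac14<b<1$.

Let $\beta_1,\beta_2$ be the fixed points of $g_0$ and $\mu_1,\mu_2$ their multipliers. The function
$$\Psi=(1-\mu_1)(1-\mu_2)$$
is holomorphic on $\De$. The family $g_0$ is unfolded, so $\Psi$ has a single, simple zero $t_r$, the parabolic endpoint of $W$ \cite{DouHub}.

At $t_0$ the fixed points are complex conjugate. Quadratic-like maps of definite modulus with bounded $b$ form a compact set up to scale. Hence $|g_0(x)-x|\asymp|x-\beta_1|^2/|\beta_1|$ on the real interval containing the first $N_1$ points. It follows that $N_1\lesssim|\beta_1|/|\mathrm{Im}\,\beta_1|\asymp1/|1-\mu_1|$, that is,
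\begin{equation}\label{equPsi}
|\Psi(t_0)|\lesssim N_1^{-2}.
\end{equation}

Let $Q$ be the $c|t_0-t_c|$-neighbourhood of the segment $[t_c,t_0]$. For small $c$ it is bounded in $\De$, so $g_0$ has definite modulus on it. Away from $t_c$, the two-valued function $v/\beta_i$ omits $0,1,\infty$, and both values are bounded at $t_0$. By Schottky's theorem on the double cover, they are bounded along $\partial Q$. So the straightening parameter, and with it $\Psi$, is bounded on $\partial Q$. By the maximum principle $\Psi$ is bounded on $Q$.

At $t_c$, the map $g_0$ is uniformly quasiconformally conjugate to $x^2$, so $|\Psi(t_c)|\gtrsim1$. Thus $|t_0-t_c|\Psi(t)/(t-t_r)$ is bounded and non-vanishing on $Q$, and has modulus $\gtrsim1$ at $t_c$. By Harnack's inequality $|\Psi(t_0)|\gtrsim\rho$. Now use \eqref{equPsi}.
\end{proof}

\begin{prop}\label{propStep}
Let $0<\delta\le\frac12$. For a child $\De'$ with cascade length $N\ge0$, and $t\in P'$,
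$$\frac1{\tau'\La'^{\,2-\delta}}\lesssim\frac{q^{2-\delta}}{(1+N)^2}\cdot\frac1{\tau\La^{2-\delta}}.$$
\end{prop}
\begin{proof}
By Corollary~\ref{corSpeed}, $\tau'\asymp\tau(\Om,t)$. If $N=0$ this is $\tau$, and \eqref{equChain} concludes. If $N\ge1$, Lemma~\ref{lemBall}, Koebe's theorem and \eqref{equSizes} give
$$\tau'\asymp\frac{r(V_i,Y)}{r(\Om,t)\La E}\gtrsim\frac{|Y|}{\dist(t,W)\La E},\qquad\tau\asymp\frac{|v|}{|t-t_c|\La}.$$
Since $|v|\lesssim|Y|$, we get $\tau/\tau'\lesssim\rho E$. By \eqref{equChain}, the ratio to be estimated is $\lesssim\rho E^{\delta-1}q^{2-\delta}$. Apply Lemma~\ref{lemCascade}.
\end{proof}

\section{Summing over the nest}\label{sectSum}

For a child $\De'$, let $\bar q(\De')$ be the supremum of $q$ on $P'$. At level one put $q=1/\La$. These quantities belong to different parameters, so they cannot be summed in one phase space. We compare them with lengths of parameter intervals instead.

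\begin{prop}\label{propCount}
Let $\eps>0$. For every piece $\De$ and every $N\ge0$,
$$\sum\bar q(\De')^{1+\eps}\lesssim1,$$
where the sum is over the children with cascade length $N$. The same holds for the sum over pieces of level one.
\end{prop}
\begin{proof}
\emph{A measure of bounded mass.} If $N=0$, let $\nu$ be normalised Lebesgue measure on $P$. At level one, use Lebesgue measure on $O\cap\R$. If $N\ge1$, quasisymmetry of $h_t$ gives $\gamma>0$ with
$$\frac{|Y(t)|}{|I(t)|}\lesssim y(t)^\gamma,\qquad\text{where }y(t)=\frac{|Y_c(t)|}{|I(t_c)|}.$$
Put $d\nu=y^\gamma\,dt/\varrho$ on $A_N$. The set $A_N$ has two components, and $Y_c$ is monotone on each. The part where $2^{-k-1}\le y\le2^{-k}$ is covered by boundedly many sets $\Theta^{-1}g_0^{-N}(\frac12B)$. On each of these, $\varrho$ is comparable to the diameter. So this part has mass $\lesssim2^{-k\gamma}$, and $\nu$ has bounded mass.

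\smallskip
\emph{An interval for each child.} Choose $t_0\in P'$ with $q=q(t_0)\ge\bar q/2$. Choose points $x_\pm\in I$ on either side of $V_0\cap\R$, at distance $\asymp|I|$ from it and from $\partial I$. Continue them by a real-symmetric motion of $V$ over $\Om^-$. For $t\in P$ they stay at distance $\gtrsim|I|$ from $\partial I$. At level one, take such points in $X\subset V^*$.

Let $\psi_t$ be the inverse of the word of $\De'$, and $z_\pm(t)=\psi_t(x_\pm(t))$. At $t_0$ all critical values are real, so $\psi_{t_0}$ extends univalently to a definite complex neighbourhood of $[x_-,x_+]$. By Koebe's theorem,
$$|z_\pm-Y|\asymp q|I|\lesssim|Y|\quad\text{at }t_0.$$
We claim that $Y$ stays strictly between $z_-$ and $z_+$ on an interval $\omega=\omega(\De')$ about $t_0$ with
\begin{equation}\label{equZone}
|\omega|\asymp q|P|\quad(N=0),\qquad|\omega|\asymp\varrho\,q|I|/|Y|\quad(N\ge1).
\end{equation}
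At level one, Lemma~\ref{lemSpeed} gives this directly, with $|\omega|\asymp q$. Otherwise, consider the part of the word which is followed by $\xi$.

Suppose this part contains a letter which is not immediate. Then the images of $z_\pm$ at the time of $\xi$ lie in the cell containing $\xi$. Apply Lemma~\ref{lemSpeed}. The claim follows from \eqref{equSizes} if $N=0$, and from the lower bound of Lemma~\ref{lemBall} if $N\ge1$.

Suppose next that all its letters are immediate. If $N=0$, then $z_\pm$ are holomorphic on $\Om^-$ and Corollary~\ref{corSpeed} gives the claim. If $N\ge1$, then $z_\pm$ and $z_0=\psi_t(0)$ are holomorphic on $\De$. On $\bB$, the function $1-Y/z_0$ omits $1$ and has at most one zero, the centre of $\De'$. The ratios $z_\pm/z_0$ omit $0$ and $1$. All three are bounded at $t_0$. By Lemma~\ref{lemZero} and Schottky's theorem, $(Y-z_\pm)/z_0$ has derivative $\lesssim1/\varrho$ within distance $\varrho/2$ of $t_0$. This proves the claim.

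Take the constants in \eqref{equZone} small. Then $\omega$ is bounded in the disc on which $z_\pm$ were just used. By the H\"older estimate of the $\lambda$-lemma for the points $z_\pm$ and $\partial I$, the ratio $q_\omega(t)=|z_+(t)-z_-(t)|/|I(t)|$ is $\gtrsim q^2$ on $\omega$. By the definition of $\nu$, $\nu(\omega)\gtrsim q$. Therefore
\begin{equation}\label{equOverlap}
\sum\bar q(\De')^{1+\eps}\lesssim\int\sum_{\omega\ni t}q_\omega(t)^{\eps/2}\,d\nu(t).
\end{equation}

\smallskip
\emph{Overlaps.} Fix $t$. The words with $\omega\ni t$ are distinct initial segments of the itinerary of $Y(t)$. At the end of each, the orbit lies in $[x_-,x_+]$. Straighten $f_t$ to a quadratic polynomial. Each letter then maps an interval, lying on one side of $0$ in $I$, onto $I$ with negative Schwarzian derivative. It expands the hyperbolic metric of $I$. At points at distance $\gtrsim|I|$ from $\partial I$, it does so by a definite factor. So the pullback of $[x_-,x_+]$ by the $j$th of these words has relative length exponentially small in $j$. This conclusion is quasisymmetrically invariant, so it holds for $f_t$. The integrand in \eqref{equOverlap} is thus bounded.
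\end{proof}

Put $M=\La|v|$. By Lemma~\ref{lemGeom}(i), $\diam\cK\asymp\max(1,\sqrt M)/\La$. In particular $M\le C_0$ on $W$, for some constant $C_0$. For a piece of level $l$, let
$$S(\De)=\{t\in P:M\le C_0e^l\}\supset W.$$

\begin{prop}\label{propFull}
For every $s>\frac12$, the sum of $(\diam S(\De))^s$ over all pieces is finite.
\end{prop}
\begin{proof}
Choose $\delta\le\frac12$ with $(2-\delta)s>1$. Let $\De_1\supset\dots\supset\De_l=\De$ be the ancestors of $\De$, with cascade lengths $N_1=0,N_2,\dots,N_l$. Let $t\in S(\De)$. By \eqref{equSizes}, Proposition~\ref{propStep} and Lemma~\ref{lemGeom}(i),
$$|t-t_c|\lesssim\frac{e^l}{\La^\delta}\cdot\frac1{\tau\La^{2-\delta}}\le C^le^{-c\delta l^2}\prod_{i=1}^l\frac{\bar q(\De_i)^{2-\delta}}{(1+N_i)^2}.$$
Raise this to the power $s$, and sum over $\De_l$, then $\De_{l-1}$, and so on. By Proposition~\ref{propCount} and the convergence of $\sum(1+N)^{-2s}$, each summation costs a constant. The total is at most $\sum_lC^le^{-cs\delta l^2}<\infty$.
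\end{proof}

For a real, non-renormalisable quadratic-like map with recurrent critical point, let $M_l$ be the value of $M$ at level $l$. Call the map \emph{slow} if $\liminf_l\frac1l\log M_l\le0$. When $M$ is large, $M\asymp(|v|/\diam\cK)^2$. So slowness is invariant under quasiconformal conjugacy.

\begin{cor}\label{corUpper}
In any transversal family, $\sum_{a\in\cA}|W_a|^s<\infty$ for every $s>\frac12$. The slow parameters form a set of Hausdorff dimension at most $\frac12$.
\end{cor}
\begin{proof}
In a full family both statements follow from Proposition~\ref{propFull}, since a slow parameter lies in $S(\De)$ at infinitely many levels. Let $t$ be a parameter of a transversal family and $\eta>0$. By Fact~\ref{factHol}, on a neighbourhood of $t$ the holonomy to the full family through $f_t$ is bi-H\"older with exponent $1-\eta$. Cover the parameter interval by finitely many such neighbourhoods. Only finitely many maximal windows are contained in none of them. Let $\eta\to0$.
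\end{proof}

\section{Lower bounds}\label{sectLower}

We use an elementary observation. Suppose $f_{t_0}^n(0)=0$, and let $\La\ge1$. Assume that $|\partial_tf_t^n(0)|\lesssim\La$ and $|(f_t^{n-1})'(x)|\lesssim\La$ whenever $|t-t_0|$ and $|x-f_t(0)|$ are $\lesssim\La^{-2}$. For a small constant $c$ and $|t-t_0|\le c^2\La^{-2}$, the map $f_t^n$ then contracts $[-c/\La,c/\La]$ into itself. So
\begin{equation}\label{equSink}
\text{all parameters within }c^2\La^{-2}\text{ of }t_0\text{ are regular.}
\end{equation}

\begin{prop}\label{propLower}
Let $t_0$ be a non-renormalisable parameter of a transversal family, with strictly preperiodic critical point. Every neighbourhood of $t_0$ contains at least $\eps^{-1/2+o(1)}$ maximal windows longer than $\eps$.
\end{prop}
\begin{proof}
The map $f=f_{t_0}$ has an acip, whose entropy equals its Lyapunov exponent $\chi>0$ \cite{deMvS}. Given $\eta>0$, Katok's horseshoe theorem provides an interval and at least $e^{k(\chi-\eta)}$ expanding branches of some $f^k$ onto it, with domains inside it and derivatives at most $e^{k(\chi+\eta)}$.

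Consider orbits which do the following. They follow the critical orbit and then its periodic cycle for a long fixed time. They pass along a fixed path to the horseshoe, follow any $j$ of its branches, and reach $0$ along a fixed path. This gives $e^{jk(\chi-\eta)}$ starting points $x$ near $f(0)$. The derivatives along these orbits are $\lesssim e^{jk(\chi+\eta)}$. Until they reach $0$, the orbits avoid a neighbourhood of $0$ which depends neither on $j$ nor on the initial fixed time.

By hyperbolicity, the inverse branches along these orbits are holomorphic on a common neighbourhood of $(t_0,0)$. If the initial time is long, each continuation $x(t)$ is $C^1$-close to that of the preperiodic point $f(0)$. By transversality, $f_t(0)=x(t)$ at some $t$ as close to $t_0$ as we wish. By Harnack's inequality the derivative there is $\lesssim e^{jk(\chi+2\eta)}$.

Restrictive intervals of parameters near $t_0$ are small. So these superattracting parameters are centres of distinct maximal windows. By \eqref{equSink}, their lengths are $\gtrsim e^{-2jk(\chi+2\eta)}$. Let $\eta\to0$.
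\end{proof}

To separate $D$ from $\frac12$ we need divergence at the critical exponent. We use Tsujii's form of the Benedicks--Carleson theorem; compare the proofs of \cite[Lemma~3.1 and Proposition~4.5]{DobMih}.

\begin{fact}[\cite{Tsu}]\label{factTsu}
In a transversal family with non-positive Schwarzian derivative, a positive measure set of non-renormalisable Collet--Eckmann parameters $t_0$ has the following property. There are $c>0$ and infinitely many $n$ such that, with $\La=|(f_{t_0}^{n-1})'(f_{t_0}(0))|$,
$$|\partial_tf_t^n(0)|\asymp|(f_t^{n-1})'(x)|\asymp\La\quad\text{for }|t-t_0|,\ |x-f_t(0)|\le c/\La .$$
\end{fact}

\begin{prop}\label{propDiv}
For such a family $G$, $\sum_{a\in\cA}|a|_G^{1/2}=\infty$.
\end{prop}
\begin{proof}
Take $t_0$ and $n$ as in Fact~\ref{factTsu}; constants may depend on $t_0$. As $t$ ranges within $c/\La$ of $t_0$, the point $f_t^n(0)$ sweeps an interval of definite length. Preimages of $0$ are dense, so the middle of this interval contains one of bounded order. For large $n$ we thus find a superattracting parameter within $c/\La$ of $t_0$ to which \eqref{equSink} applies. It lies in a maximal window $W_a$ with $|a|_G\gtrsim\La^{-2}$.

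As $t_0$ lies in no window, it is within $C|a|_G^{1/2}$ of $T_a$ for infinitely many $a$. For some $C$ this holds on a set of positive measure. The Borel--Cantelli lemma concludes.
\end{proof}

\section{Proofs of the theorems}\label{sectAll}

Let $F$ be a transversal family. Let $\cG$ be the closure of the set consisting of $F$, the quadratic family, and all their renormalised families. By Fact~\ref{factRen}, $\cG$ is compact; it is invariant under $G\mapsto G_w$.

Cover $\cG$ by finitely many sets on which Fact~\ref{factHol} applies, and use Corollary~\ref{corUpper} for one family in each. We obtain
\begin{equation}\label{equTail}
\sum_{a\in\cA}m(a)^s<\infty\quad\text{for all }s>\tfrac12,\qquad\text{where }m(a)=\sup_{G\in\cG}|W_a(G)|.
\end{equation}
Maps with an attracting fixed point fill a definite part of each family. So by compactness there is $\theta<1$ with
\begin{equation}\label{equTheta}
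\sup_{G\in\cG}\sum_{a\in\cA}|a|_G\le\theta,\qquad\text{and}\qquad\inf_{G\in\cG}|w|_G>0\ \text{ for each }w.
\end{equation}
Finally, by Facts~\ref{factHol} and~\ref{factRen}, for every $\eta>0$ there are $L$ and $C$ such that
\begin{equation}\label{equForget}
|v|_{G_x}\le C|v|_{G'_x}^{1-\eta}\qquad\text{for all }G,G'\in\cG,\ x\in\cA^L\text{ and words }v.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmPlateau}, for $F$]
By \eqref{equTail} and \eqref{equTheta}, for $s>\frac12$ the sum of $|W|^s$ over plateaus of positive entropy is at most $\sum_k\theta^{ks}\sum_am(a)^s<\infty$. This gives the upper bound. Since the entropy is not constant on $J$, this interval contains a parameter with strictly preperiodic critical point all of whose renormalisations have period two. Apply Proposition~\ref{propLower} to its last renormalisation.
\end{proof}

Let $D(F)$ be the exponent of convergence of $\sum_w|w|_F^s$. Say that $s$ is \emph{achieved} if there is a finite set $\cB$ of words of the same positive length such that
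$$\sum_{w\in\cB}|w|_G^s\ge1\qquad\text{for all }G\in\cG .$$

\begin{lem}\label{lemCantor}
If $s$ is achieved, then every window of $F$ contains $\gtrsim\eps^{-s}$ hyperbolic intervals longer than $\eps$, for small $\eps$. Its infinitely renormalisable parameters have dimension at least $s$. Moreover $D(F)\ge s$.
\end{lem}
\begin{proof}
In the window of $u$, consider the intervals $T_{uw_1\cdots w_k}$ with $w_i\in\cB$. Distribute the mass of each among its successors, in proportion to the $s$th powers of their lengths. By \eqref{equMult}, an interval $T$ receives mass $\lesssim|T|^s$.

By \eqref{equTheta}, ratios of successive lengths are bounded below. So the first of these intervals to be shorter than $\eps$ have length $\asymp\eps$, and their interiors are disjoint. There are therefore $\gtrsim\eps^{-s}$ of them. Each meets its own hyperbolic interval in a set of comparable length. Any interval of length $\eps$ has mass $\lesssim\eps^s$, which bounds the dimension from below.
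\end{proof}

\begin{lem}\label{lemBlocks}
If $s>\frac12$ and $\sum_w|w|_F^s=\infty$, then every $s'\in(0,s)$ is achieved.
\end{lem}
\begin{proof}
Choose $\eta$ with $s'<s''=s(1-\eta)^2$, and $L$ as in \eqref{equForget}. By \eqref{equTail}, all but finitely many words $a_1\cdots a_L$ together satisfy $\sum\prod_im(a_i)^s\le\frac12$. Call the finitely many others \emph{good}.

Cut each word $w$ into blocks of length $L$ and a shorter remainder. The words with no good block contribute a finite amount to $\sum|w|_F^s$. Write any other word as $uxv$, where $x$ is its first good block. The possible prefixes satisfy $\sum_u|u|_F^s\le2$. By \eqref{equMult} and \eqref{equForget},
$$|uxv|_F\le C|u|_F\,|v|_{F_x}^{1-\eta}.$$
Hence $\sum_v|v|_{F_x}^{s(1-\eta)}=\infty$ for some good $x$.

Put $r_v=\inf_G|xv|_G$. By \eqref{equTheta} and \eqref{equForget}, $|v|_{F_x}\lesssim r_v^{1-\eta}$, so $\sum_vr_v^{s''}=\infty$. As $r_v\le\theta^n$ for $v\in\cA^n$, there must be an $n$ with $\sum_{v\in\cA^n}r_v^{s'}>1$. Finitely many of these words $xv$ form the set $\cB$.
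\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thmCount} and~\ref{thmUniv}]
Let $D$ be the exponent of convergence for the quadratic family.

By \eqref{equTail}, $\sum_a|a|_G^s\to\sum_a|a|_G$ uniformly on $\cG$ as $s\to1$. By \eqref{equTheta}, the supremum over $G$ is less than $1$ for some $s<1$. Then \eqref{equMult} gives $D<1$.

Next, take for $F$ the quadratic family itself. All families in $\cG$ then have non-positive Schwarzian derivative, and each $|a|_G$ is continuous in $G$. By Proposition~\ref{propDiv} and compactness, a finite set of letters satisfies $\sum|a|_G^{1/2}\ge2$ for all $G$. So some $s>\frac12$ is achieved, and $D>\frac12$ by Lemma~\ref{lemCantor}.

Return to a general $F$. Lemmas~\ref{lemCantor} and~\ref{lemBlocks} apply both to $F$ and to the quadratic family, with the same set $\cG$. Hence $D(F)=D$, and every $s\in(0,D)$ is achieved. Since $J$ contains a window, Lemma~\ref{lemCantor} gives the lower bounds for the count and the dimension.

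For $s>D$,
$$\sum_{u,a}|W_{ua}|^s\le\sum_u|u|_F^s\sum_am(a)^s<\infty .$$
This bounds the number of hyperbolic intervals longer than $\eps$ by $C\eps^{-s}$. It also bounds the dimension by $s$, as an infinitely renormalisable parameter lies in infinitely many windows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDim}]
Infinitely renormalisable maps are neither regular nor stochastic, and they form a set of dimension $D>\frac12$, in $J$ and in the whole family. It remains to prove the second statement.

Discard the countably many parabolic parameters. Consider a non-regular parameter which is only finitely often renormalisable. Its last renormalisation is a non-renormalisable map $f$ with negative Schwarzian derivative, belonging to one of the countably many families $F_w$. By Corollary~\ref{corUpper}, it suffices to show that $f$ has an acip unless it is slow.

If the critical point is not recurrent, this is Misiurewicz's theorem \cite{Mis}. Otherwise we use the criterion of Martens and Nowicki \cite{MarNow}. It gives an acip provided the square roots of the ratios of lengths of consecutive intervals of the real principal nest are summable.

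If $f$ is not slow, then $M_l\ge e^{cl}$ for some $c>0$ and all large $l$. At level $l$, put $x_j=\La|V^j\cap\R|$. By Lemma~\ref{lemGeom}(i), $x_{j+1}\lesssim\sqrt{x_j}$ for $j\le N$. For these $j$ we also have $x_j\ge M_l$, since $v\in V^j$. So for large $l$ the $x_j$ decrease at least geometrically, and
$$\sum_{j=0}^N\Big(\frac{x_{j+1}}{x_j}\Big)^{1/2}\lesssim\sum_{j=0}^Nx_j^{-1/4}\lesssim M_l^{-1/4}.$$
This is summable over $l$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corFat}]
Up to $O(\eps)$, each measure equals $\sum\min(|\omega|,2\eps)$, summed over the hyperbolic intervals or the plateaus $\omega$. This is at least $\eps$ times the number of $\omega$ longer than $\eps$. For $s\le1$ it is at most $(2\eps)^{1-s}\sum|\omega|^s$. The last sum is finite for $s>D$ in the first case, and for $s>\frac12$ in the second.
\end{proof}

\end{document}
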